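\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\title{On sparse graphs with polynomially large size-Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
The size-Ramsey number $\hat r(H)$ is the least number of edges of a graph which contains a monochromatic copy of $H$ however its edges are $2$--colored. R\"odl and Szemer\'edi conjectured that there are $n$--vertex graphs of bounded degree with $\hat r(H)\geq n^{1+\varepsilon}$. We prove such a bound as soon as the degrees are allowed to grow as an arbitrarily small power of $\log n$. We construct bipartite $2$--degenerate graphs of maximum degree $O(\log^2 n)$ with $\hat r(H)\geq n^{5/4-o(1)}$ and, for $3\leq\Delta\leq\log n$, graphs of maximum degree at most $\Delta$ with $\hat r(H)\geq n^{1+c\log\Delta/\log\log n}$. The conjecture itself remains open. The construction also yields bipartite graphs of maximum degree three whose $q$--color degree Ramsey number is at least exponential in $q$.
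\end{abstract}

\maketitle

\section{Introduction}

The size-Ramsey number $\hat r(H)$, introduced in \cite{EFRS}, measures how few edges a graph $G$ can have if each $2$--coloring of its edges is to produce a monochromatic copy of $H$. Write
$$
f(n,\Delta):=\max\big\{\hat r(H):\;H\mbox{ has $n$ vertices and maximum degree at most $\Delta$}\big\}.
$$
Beck \cite{Beck} asked if $f(n,\Delta)=O(n)$ for fixed $\Delta$. R\"odl and Szemer\'edi \cite{RS} showed that this fails for $\Delta=3$, and conjectured that for fixed $\Delta\geq 3$, some $\varepsilon>0$ and all large $n$,
$$
n^{1+\varepsilon}\leq f(n,\Delta)\leq n^{2-\varepsilon}.
$$
The second inequality was proved in \cite{KRSS}, and the exponent has since been improved several times; see \cite{DP,AB,CDMM}. The first inequality is open. According to the recent accounts \cite{Conlon,CDMM}, the strongest result in its direction is the bound $f(n,3)\geq cn\exp(c\sqrt{\log n})$ of Tikhomirov \cite{Tik}.

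There are two familiar reasons for a size-Ramsey number to exceed $n^{1+\varepsilon}$. One is the presence of vertices of polynomially large degree, which matters already for trees \cite{Beck}. The other is that the ordinary Ramsey number may be this large, as happens for some graphs with degrees of order $\log n$ \cite{GRR}. Neither applies to graphs of polylogarithmic maximum degree and bounded degeneracy, whose Ramsey numbers are linear \cite{Lee}. (A graph is {\it $r$--degenerate} if its vertices can be ordered so that each has at most $r$ earlier neighbors.) To our knowledge, no bound of the form $n^{1+\varepsilon}$ was available for such graphs, nor for any graphs of maximum degree $o(\log n)$. Our main result gives one, with an explicit exponent. Throughout, $c,C>0$ denote universal constants whose values may change from line to line.

\begin{theorem}\label{th:main}
For all sufficiently large $n$ there is a bipartite $2$--degenerate graph $H$ with $n$ vertices and maximum degree at most $C\log^2 n$ such that
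$$
\hat r(H)\geq \frac{n^{5/4}}{\log^3 n}.
$$
\end{theorem}

For comparison, $2$--degenerate graphs of bounded maximum degree satisfy $\hat r(H)\leq n^{3/2+o(1)}$ \cite{AB}. The degrees in Theorem~\ref{th:main} can be lowered at the expense of the exponent.

\begin{theorem}\label{th:delta}
For all sufficiently large $n$ and all integers $3\leq \Delta\leq\log n$,
$$
f(n,\Delta)\geq n^{1+c\log\Delta/\log\log n}.
$$
The bound is witnessed by a bipartite $2$--degenerate graph.
\end{theorem}

Thus the lower bound conjectured by R\"odl and Szemer\'edi holds for maximum degree $\log^\delta n$, for each fixed $\delta>0$. For constant $\Delta$, Theorem~\ref{th:delta} improves on \cite{Tik} but falls short of the conjecture, because of the term $\log\log n$ in the exponent.

The construction also bears on a companion of Beck's question. The {\it $q$--color degree Ramsey number} of $H$ is the least maximum degree of a graph which contains a monochromatic copy of $H$ under every $q$--coloring of its edges. It is not known whether this number is bounded in terms of $q$ and the maximum degree of $H$ \cite{KMW}. For each fixed bipartite $H$ it grows at most polynomially in $q$, by the K\H{o}v\'ari--S\'os--Tur\'an theorem. We show that a uniform bound, if there is one, must be at least exponential even in the bipartite case.

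\begin{theorem}\label{th:degree}
For every $q\geq 2$ there is a bipartite graph of maximum degree three whose $q$--color degree Ramsey number is at least $2^{q/64-2}$.
\end{theorem}

We take two ideas from earlier work. As in \cite{RS,Tik}, we color red all edges meeting a small vertex set, which consists of the vertices of high degree and the vertices able to play a certain role in a copy of $H$. As in \cite{Tik}, we bound the number of the latter by a union bound over all possible balls in the host graph. In \cite{Tik} this union bound shows that most random pieces of $H$ do not fit into a given ball. If the host has maximum degree $D$, the pieces need a polynomial in $D$ number of vertices, so the balls have radius of order $\log D$, and one is led to the restriction $D^{C\log D}\leq n$.

We instead allow a random piece to be embedded, and use the union bound to show that its image must be {\it clustered}: most of it lies within distance two of a single vertex. An adjacent piece of twice the size then lies mostly within distance three of that vertex, so it is clustered in turn. Continuing in this way, we reach a piece of size $n^{1-o(1)}$ without ever inspecting a ball of radius more than four. The clustering step is close in spirit to the nonlinear Poincar\'e inequalities for random graphs in \cite{ADTT}, although we do not use those results.

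\section{Proof of Theorems~\ref{th:main} and~\ref{th:delta}}

Fix an integer $k\geq 3$ and an even integer $L\geq 2$, and set
$$
m:=2^k;\qquad d:=12k^2;\qquad R:=\frac{5L}{2}-1.
$$
Theorem~\ref{th:main} corresponds to $L=2$ and $R=4$.

\begin{defi}
The {\bf butterfly} is the graph on $V:=\{0,1,\dots,k\}\times\{0,1\}^k$ in which $(j-1,a)$ is joined to $(j,b)$ whenever $a$ and $b$ agree in all coordinates other than the $j$--th. For $0\leq j\leq k$ and $z\in\{0,1\}^k$, the set
$$
B_j(z):=\big\{(j,a):\;a_i=z_i\mbox{ for all }i>j\big\}
$$
is called a {\bf block}. For every $x\in V$, let $\xi_1(x),\dots,\xi_d(x)$ be uniform random elements of the block containing $x$, all choices being independent.
\end{defi}

\begin{Remark}\label{rem:blocks}
The blocks partition $V$, there are fewer than $2m$ of them, and $|B_j(z)|=2^j$. A block $B$ belongs to the chain $B_0(z),\dots,B_k(z)$ for exactly $|B|$ values of $z$. In the butterfly, each vertex of $B_j(z)$ has exactly one neighbor in $B_{j-1}(z)$, and each vertex of $B_{j-1}(z)$ has exactly two neighbors in $B_j(z)$; see Figure~\ref{fig}.
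\end{Remark}

\begin{figure}[h]
\caption{The butterfly for $k=3$, with a chain of blocks shaded.}
\label{fig}
\centering
\begin{tikzpicture}[scale=0.85]
\foreach \j/\w in {0/0.3,1/1.3,2/3.3,3/7.3}
 {\fill[gray!30,rounded corners] (-0.3,\j-0.22) rectangle (\w,\j+0.22);}
\foreach \a in {0,...,7} {\draw (\a,0)--(\a,3);}
\foreach \a/\b in {0/1,2/3,4/5,6/7} {\draw (\a,0)--(\b,1) (\b,0)--(\a,1);}
\foreach \a/\b in {0/2,1/3,4/6,5/7} {\draw (\a,1)--(\b,2) (\b,1)--(\a,2);}
\foreach \a/\b in {0/4,1/5,2/6,3/7} {\draw (\a,2)--(\b,3) (\b,2)--(\a,3);}
\foreach \a in {0,...,7} {\foreach \j in {0,...,3} {\fill (\a,\j) circle (2.2pt);}}
\end{tikzpicture}
\end{figure}

\begin{defi}\label{def:scattered}
Let $K$ be a graph. A block $B$ is {\bf scattered in $K$} if there are a set $A\subset B$ with $|A|\geq |B|/2$ and a map $\psi:A\to V(K)$ such that
\begin{itemize}
\item[(i)] for every $x\in A$, more than $|B|/(2k)$ elements $y\in A$ satisfy $\dist_K(\psi(x),\psi(y))>L$;
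\item[(ii)] $\dist_K(\psi(x),\psi(\xi_i(x)))\leq L$ whenever $i\leq d$ and both $x$ and $\xi_i(x)$ lie in $A$.
\end{itemize}
\end{defi}

\begin{lemma}\label{lem:one}
For every block $B$ and every non-random graph $K$ with at most $2m$ vertices,
$$
\Prob\{B\mbox{ is scattered in }K\}\leq (2m)^{-2|B|}.
$$
\end{lemma}
\begin{proof}
There are at most $(2m+1)^{|B|}\leq (3m)^{|B|}$ pairs $(A,\psi)$. Fix one which has $|A|\geq|B|/2$ and satisfies (i); these conditions involve no randomness. For (ii) to hold, each of the $d|A|$ independent variables $\xi_i(x)$, $x\in A$, has to miss a prescribed subset of $B$ of size more than $|B|/(2k)$. The probability of this is at most
$$
\Big(1-\frac1{2k}\Big)^{d|B|/2}\leq e^{-3k|B|}.
$$
Since $12m^3=12\cdot 8^k\leq e^{3k}$ for $k\geq 3$, we have $3m\,e^{-3k}\leq (2m)^{-2}$, which gives the estimate.
\end{proof}

The bound is strong enough to treat all small graphs $K$ at once.

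\begin{cor}\label{cor:all}
With probability at least $1/2$, both of the following hold.
\begin{itemize}
\item[(a)] For every $1\leq t\leq m$ and every graph $K$ with $t$ edges and no isolated vertices, the sizes of the blocks scattered in $K$ add up to at most $3t$.
\item[(b)] For every $y\in V$ there are at most $2d$ pairs $(x,i)$ with $\xi_i(x)=y$.
\end{itemize}
\end{cor}
\begin{proof}
Fix $K$ as in (a), and let $Z_K$ be the total size of the blocks scattered in $K$. Whether $B$ is scattered depends only on the variables $\xi_i(x)$ with $x\in B$, so these events are independent for distinct blocks. As $K$ has at most $2t\leq 2m$ vertices, Lemma~\ref{lem:one} gives
$$
\Exp\,(2m)^{Z_K}\leq\prod_B\big(1+(2m)^{-|B|}\big)\leq\Big(1+\frac1{2m}\Big)^{2m}\leq e.
$$
Hence $\Prob\{Z_K>3t\}\leq e(2m)^{-3t}$. The variable $Z_K$ depends only on the isomorphism type of $K$. Listing the endpoints of the edges shows that there are at most $(2t)^{2t}\leq(2m)^{2t}$ types with $t$ edges. Therefore (a) fails with probability at most
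$$
\sum_{t\geq1}e(2m)^{-t}=\frac{e}{2m-1}<\frac14.
$$
For a given $y$, the number of pairs in (b) is binomial with mean $d$. By Chernoff's inequality, (b) fails with probability at most $(k+1)m\,e^{-d/3}<1/4$.
\end{proof}

From this point on, we fix values of the $\xi_i(x)$ for which (a) and (b) hold. The next definition lists the properties of $H$ that the argument needs.

\begin{defi}
A connected graph $H$ with $V\subset V(H)$ is an {\bf $L$--model} if it has a matching with $|V|$ edges, $\dist_H(x,y)\leq L-1$ for every edge $xy$ of the butterfly, and $\dist_H(x,\xi_i(x))\leq L$ for all $x\in V$ and $i\leq d$.
\end{defi}

All three theorems rest on the following lemma.

\begin{lemma}\label{lem:key}
Let $H$ be an $L$--model, let $D$ be a positive integer with $3D^R\leq m$, and let $G$ be a graph of maximum degree at most $D$. Then there are sets $U_z\subset V(G)$, $z\in\{0,1\}^k$, such that
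\begin{itemize}
\item each vertex $v$ of $G$ lies in $U_z$ for at most $3\deg_G(v)D^{R-1}$ values of $z$;
\item each copy of $H$ in $G$ meets each of the sets $U_z$.
\end{itemize}
\end{lemma}
\begin{proof}
For $s\geq1$, the number of paths in $G$ which start at a vertex $v$ and have between $1$ and $s$ edges is at most
\begin{equation}\label{eq:paths}
\deg_G(v)\sum_{i=0}^{s-1}(D-1)^i\leq \deg_G(v)D^{s-1}.
\end{equation}
For a non-isolated vertex $v$, let $K_v$ be the subgraph formed by the edges of $G$ that have an endpoint within distance $R-1$ of $v$. Each such edge is the last edge of a path of length at most $R$ starting at $v$. So $K_v$ has at most $\deg_G(v)D^{R-1}\leq m$ edges. Put
$$
U_z:=\big\{v:\;v\mbox{ is not isolated, and one of }B_0(z),\dots,B_k(z)\mbox{ is scattered in }K_v\big\}.
$$
By Remark~\ref{rem:blocks}, the number of $z$ with $v\in U_z$ is at most the total size of the blocks scattered in $K_v$. The first assertion thus follows from Corollary~\ref{cor:all}(a).

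For the second, suppose that $\phi$ is an embedding of $H$ into $G$ whose image misses $U_z$, and write $B_j:=B_j(z)$. We claim that for every $0\leq j\leq k$ there are a vertex $x_j\in B_j$ and a set $S_j\subset B_j$ such that
\begin{equation}\label{eq:cluster}
|S_j|\geq\Big(1-\frac{j}{2k}\Big)2^j\qquad\mbox{and}\qquad \dist_G(\phi(x_j),\phi(y))\leq L\mbox{ for all }y\in S_j.
\end{equation}
For $j=0$ the block is a single vertex, and we take $S_0=B_0$. Let $j\geq1$, and assume that $x_{j-1}$ and $S_{j-1}$ have been found. Set $v:=\phi(x_{j-1})$, and let $A$ consist of the vertices of $B_j$ that have a butterfly neighbor in $S_{j-1}$. By Remark~\ref{rem:blocks},
$$
|A|=2|S_{j-1}|\geq\Big(1-\frac{j-1}{2k}\Big)2^j\geq\frac{|B_j|}{2}.
$$
Since $H$ is an $L$--model, no vertex in the image of $\phi$ is isolated, and $\phi(A)$ lies within distance $L+(L-1)\leq R-1$ of $v$. In particular, $\phi(A)\subset V(K_v)$.

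Suppose that $x$ and $\xi_i(x)$ both lie in $A$. Their images are joined in $G$ by a path of length at most $L$. Every edge of this path has an endpoint within distance $L/2-1$ of an end of the path, and hence within distance
$$
(2L-1)+(L/2-1)=R-1
$$
of $v$. The path is therefore contained in $K_v$. We have checked that $A$ and the restriction of $\phi$ to $A$ satisfy condition (ii) of Definition~\ref{def:scattered} with $K=K_v$. But $v\notin U_z$, so $B_j$ is not scattered in $K_v$, and condition (i) must fail. That is, for some $x_j\in A$, all but at most $2^j/(2k)$ elements $y\in A$ satisfy
$$
\dist_G(\phi(x_j),\phi(y))\leq\dist_{K_v}(\phi(x_j),\phi(y))\leq L.
$$
Letting $S_j$ be the set of these $y$, we obtain \eqref{eq:cluster}.

As $\phi$ is injective, \eqref{eq:cluster} with $j=k$ exhibits a ball of radius $L$ in $G$ with at least $m/2$ vertices. By \eqref{eq:paths}, such a ball has at most $1+D^L\leq 1+m/3<m/2$ vertices, a contradiction.
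\end{proof}

\begin{cor}\label{cor:size}
Every $L$--model $H$ satisfies
$$
\hat r(H)\geq\frac{(k+1)m}{8}\Big(\frac m3\Big)^{1/R}.
$$
\end{cor}
\begin{proof}
Let $D:=\lfloor(m/3)^{1/R}\rfloor$, so that $D\geq\frac12(m/3)^{1/R}$. Recall that $|V|=(k+1)m$. It suffices to show that any graph $G$ with $M<|V|D/4$ edges has a $2$--coloring with no monochromatic copy of $H$.

Let $W$ be the set of vertices of $G$ of degree greater than $D$; then $|W|\leq 2M/D$. Apply Lemma~\ref{lem:key} to $G-W$. Averaging over the $m$ values of $z$, we find one with
$$
|U_z|\leq\frac1m\sum_{v}3\deg_G(v)D^{R-1}=\frac{6MD^{R-1}}{m}\leq\frac{2M}{D}.
$$
Color an edge red if it meets $W\cup U_z$, and blue otherwise. A red matching has at most $|W\cup U_z|\leq 4M/D<|V|$ edges, so there is no red copy of $H$. Since $H$ has no isolated vertices, a blue copy of $H$ would lie in $G-W$ and miss $U_z$, which Lemma~\ref{lem:key} rules out.
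\end{proof}

It remains to build models with the required degrees. Let $H_k$ be the graph obtained from the butterfly by adding, for each $x\in V$ and $i\leq d$, a new vertex $w_{x,i}$ with neighborhood $\{x,\xi_i(x)\}$. The butterfly is connected and the edges $xw_{x,1}$ form a matching, so $H_k$ is an $L$--model. It has $(k+1)(d+1)m$ vertices. By Corollary~\ref{cor:all}(b), its degrees are at most $4+d+2d\leq 4d$.

The graph $H_k$ is bipartite: split the vertices $(j,a)$ according to the parity of $j$, and put $w_{x,i}$ on the side opposite to $x$ and $\xi_i(x)$. It is also $2$--degenerate: list the vertices $(j,a)$ in increasing order of $j$, followed by the vertices $w_{x,i}$. In both proofs below we add isolated vertices to reach exactly $n$ vertices; this cannot decrease the size-Ramsey number.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $L=2$, and let $k$ be the largest integer with $(k+1)(12k^2+1)2^k\leq n$. Then $k$ is of order $\log n$, and $m\geq cn/\log^3n$. The degrees of $H_k$ are at most $48k^2\leq C\log^2n$. Corollary~\ref{cor:size} with $R=4$ gives
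$$
\hat r(H_k)\geq c\,k\,m^{5/4}\geq\frac{c\,n^{5/4}}{\log^{11/4}n}\geq\frac{n^{5/4}}{\log^3 n}
$$
for large $n$.
\end{proof}

Now let $\Delta\geq3$, let $h$ be the least integer with $(\Delta-1)^h\geq4d$, and take $L=2h+2$. Define $H_{k,\Delta}$ by replacing each vertex $x\in V$ of $H_k$ with a complete $(\Delta-1)$--ary tree of depth $h$ rooted at $x$, and reattaching the edges of $H_k$ at $x$ to distinct leaves of this tree. Each tree has at most $2(\Delta-1)^h\leq8\Delta d$ vertices.

The graph $H_{k,\Delta}$ is connected and has maximum degree at most $\Delta$. Butterfly neighbors are now at distance at most $2h+1$, and $\dist(x,\xi_i(x))\leq 2h+2$. Choosing one edge in each tree gives a matching with $|V|$ edges. Thus $H_{k,\Delta}$ is an $L$--model, and
\begin{equation}\label{eq:R}
R=5h+4\leq 9+\frac{5\log(48k^2)}{\log(\Delta-1)}.
\end{equation}
The bipartition of $H_k$ extends to $H_{k,\Delta}$ once the leaves of each tree are given the side formerly occupied by its root. Finally, the leaves of the trees and the vertices $w_{x,i}$ have degree at most two, and deleting them leaves a forest, so $H_{k,\Delta}$ is $2$--degenerate.

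\begin{proof}[Proof of Theorem~\ref{th:delta}]
Choose $k$ so that $m\leq n/\log^5n<2m$. As $\Delta\leq\log n$, the graph $H_{k,\Delta}$ has at most $(k+1)m(8\Delta d+d)\leq Cm\log^4n\leq n$ vertices, and \eqref{eq:R} gives $R\leq C\log\log n/\log\Delta$. By Corollary~\ref{cor:size},
$$
\hat r(H_{k,\Delta})\geq\frac{c\,n^{1+1/R}}{\log^{10}n}\geq n^{1+1/(2R)}.
$$
The last inequality holds for large $n$ because $n^{1/(2R)}\geq\exp(c\log n/\log\log n)$.
\end{proof}

\section{Proof of Theorem~\ref{th:degree}}

Here the host graph may have any number of edges, so no single set $U_z$ need be small. We shall use different sets $U_z$ in different parts of the host.

\begin{lemma}\label{lem:color}
Let $G$ be a finite graph of maximum degree at most $D\geq1$, and let $(U_z)_{z\in Z}$ be a finite non-empty family of subsets of $V(G)$ such that each vertex lies in $U_z$ for at most $|Z|/4$ values of $z$. Then the edges of $G$ can be colored with at most $64(\lfloor\log_2D\rfloor+1)$ colors so that every connected monochromatic subgraph misses one of the sets $U_z$.
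\end{lemma}
\begin{proof}
Write $\rho(F)$ for the largest eigenvalue of the adjacency matrix of a graph $F$. We show that in any subgraph $F$ of $G$ some of the edges can be colored with $64$ colors, in the required manner, so that the remaining edges form a graph $F'$ with $\rho(F')\leq\rho(F)/2$. We have $\rho(G)\leq D$, while $\rho(F)\geq1$ whenever $F$ has an edge. So $\lfloor\log_2D\rfloor+1$ such rounds, each with new colors, prove the lemma.

Treating components separately, we may assume that $F$ is connected and has an edge. Let $\rho:=\rho(F)$, and let $(p_v)$ be a corresponding eigenvector with positive entries. Give each edge $uv$ the weight $w(uv):=p_up_v$, so that the edges at $v$ have total weight $\rho p_v^2$.

Say that a function $g:V(F)\to Z$ {\it captures} an edge $uv$ if $g(u)=g(v)$ and $u,v\notin U_{g(u)}$. Choose $g_1,\dots,g_{64}$ to maximize the total weight of the edges captured by at least one of them. Color each captured edge with the least $i$ such that $g_i$ captures it, and let $F'$ consist of the other edges. On a connected subgraph of color $i$ the function $g_i$ takes a single value $z$, and the subgraph misses $U_z$, as required.

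Fix a non-empty set $S\subset V(F)$. Pick $i\leq64$ and $z\in Z$ independently and uniformly at random, and redefine $g_i$ to equal $z$ on $S$. Each edge of $F'[S]$ becomes captured with probability at least $1/2$. An edge can cease to be captured only if it meets $S$ and $g_i$ was the only function capturing it, which has probability at most $1/64$. By maximality,
$$
\frac12\,w(F'[S])\leq\frac{\rho}{64}\sum_{v\in S}p_v^2.
$$
Consequently, there is $v\in S$ such that the edges of $F'[S]$ at $v$ have total weight at most $\rho p_v^2/16$. Starting with $S=V(F)$, remove such vertices one at a time, and orient every edge of $F'$ away from the endpoint removed first. For all vertices $v$ and $u$ we then have
$$
\sum_{u':\,v\to u'}p_{u'}\leq\frac{\rho}{16}\,p_v,\qquad\sum_{v':\,v'\to u}p_{v'}\leq\rho\,p_u.
$$
We finish with a weighted form of a standard eigenvalue estimate for oriented graphs (see \cite{Hayes}). For any real vector $(y_v)$,
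$$
2\sum_{v\to u}y_vy_u\leq\sum_{v\to u}\Big(\frac{4p_u}{p_v}\,y_v^2+\frac{p_v}{4p_u}\,y_u^2\Big)\leq\Big(\frac\rho4+\frac\rho4\Big)\sum_vy_v^2.
$$
Hence $\rho(F')\leq\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:degree}]
The statement is trivial for $q<64$. Otherwise put $D:=2^{\lfloor q/64\rfloor-1}$ and $H:=H_{k,3}$. By \eqref{eq:R} we have $R\leq C\log k$, so we can take $k$ large enough that $12D^R\leq m$. Let $G$ have maximum degree at most $D$. Lemma~\ref{lem:key} provides $m$ sets $U_z$, each meeting every copy of $H$ in $G$, with no vertex lying in more than $3D^R\leq m/4$ of them. Color $G$ as in Lemma~\ref{lem:color}, using at most $64\lfloor q/64\rfloor\leq q$ colors. Since $H$ is connected, a monochromatic copy of $H$ would miss some $U_z$, which is impossible. The $q$--color degree Ramsey number of $H$ therefore exceeds $D\geq2^{q/64-2}$.
\end{proof}

\begin{thebibliography}{99}

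\bibitem{AB}
P. Allen and J. B\"ottcher, Partition universality for graphs of bounded degeneracy and degree, arXiv:2211.15819.

\bibitem{ADTT}
D. J. Altschuler, P. Dodos, K. Tikhomirov and K. Tyros, Metric Poincar\'e inequalities for graphs, preprint, 2025.

\bibitem{Beck}
J. Beck, On size Ramsey number of paths, trees and circuits. II, in: Mathematics of Ramsey theory, Springer, Berlin, 1990, 34--45.

\bibitem{CDMM}
M. Campos, G. Dahia, J. P. Marciano and G. O. Mota, Size-Ramsey for bounded-degree graphs via containers, arXiv:2612.15401.

\bibitem{Conlon}
D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.

\bibitem{DP}
N. Dragani\'c and K. Petrova, Size-Ramsey numbers of graphs with maximum degree three, J. Lond. Math. Soc. {\bf 111} (2025), e70116.

\bibitem{EFRS}
P. Erd\H{o}s, R. J. Faudree, C. C. Rousseau and R. H. Schelp, The size Ramsey number, Period. Math. Hungar. {\bf 9} (1978), 145--161.

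\bibitem{GRR}
R. L. Graham, V. R\"odl and A. Ruci\'nski, On graphs with linear Ramsey numbers, J. Graph Theory {\bf 35} (2000), 176--192.

\bibitem{Hayes}
T. P. Hayes, A simple condition implying rapid mixing of single-site dynamics on spin systems, in: Proceedings of the 47th IEEE Symposium on Foundations of Computer Science, 2006, 39--46.

\bibitem{KMW}
W. B. Kinnersley, K. G. Milans and D. B. West, Degree Ramsey numbers of graphs, Combin. Probab. Comput. {\bf 21} (2012), 229--253.

\bibitem{KRSS}
Y. Kohayakawa, V. R\"odl, M. Schacht and E. Szemer\'edi, Sparse partition universal graphs for graphs of bounded degree, Adv. Math. {\bf 226} (2011), 5041--5065.

\bibitem{Lee}
C. Lee, Ramsey numbers of degenerate graphs, Ann. of Math. {\bf 185} (2017), 791--829.

\bibitem{RS}
V. R\"odl and E. Szemer\'edi, On size Ramsey numbers of graphs with bounded degree, Combinatorica {\bf 20} (2000), 257--262.

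\bibitem{Tik}
K. Tikhomirov, On bounded degree graphs with large size-Ramsey numbers, Combinatorica {\bf 44} (2024), 9--14.

\end{thebibliography}

\end{document}
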